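\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[shortlabels]{enumitem}
\usepackage[T1]{fontenc}
\usepackage[sc,osf]{mathpazo}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\Q}{\mathtt{Q}}
\newcommand{\DQ}{\mathsf{D}_{\Q}}
\newcommand{\X}{\mathbf{X}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\W}{\mathbf{W}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cV}{\mathcal{V}}
\DeclareMathOperator{\size}{size}
\DeclareMathOperator{\Pack}{Pack}
\DeclareMathOperator{\Fold}{Fold}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

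\title{Hardness, Folding, and Hitting Sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Guo, Kumar, Saptharishi, and Solomon (SIAM J. Comput. 2022) proved that an explicit constant-variate polynomial of degree $d$ that needs algebraic circuits of size $d^{\Omega(1)}$ gives hitting sets of polynomial size for all circuits of polynomial size and degree. Their generator consists of derivatives of the hard polynomial, and its analysis fails in small characteristic. There, the best bound under the same hypothesis is superpolynomial (Andrews, CCC 2020). Even in characteristic zero, no optimal tradeoff for all levels of hardness, like the Boolean one of Umans (JCSS 2003), has been available.

We resolve both problems. Over any perfect field, in particular any finite field, and for any constant $\epsilon>0$, we convert a constant-variate polynomial with $N$ coefficients and circuit complexity $S$ into a hitting set of size $N^{1+\epsilon}\cdot\mathrm{poly}(n,D)$ for $n$-variate circuits of degree $D$ and size $S/\mathrm{poly}(n,D,\log N)$. Thus hardness implies polynomial-time identity testing in every characteristic, and nearly maximal hardness gives hitting sets nearly linear in the circuit size. In zero or large characteristic, we also get a generator of seed length $m+1$ from a hard $m$-variate polynomial, with only a polynomial loss in hardness. This generator uses the idea of Venkitesh (ITCS 2025) of replacing derivatives by divided differences, that is, by folded evaluations.
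\end{abstract}

\newpage
\tableofcontents
\newpage

\section{Introduction and overview}\label{sec:intro}

Circuit lower bounds can be used to remove randomness from algorithms. For Boolean circuits, this tradeoff is well understood. Following Nisan and Wigderson~\cite{NW94}, it was shown that exponential lower bounds for $\mathsf{E}$ imply $\mathsf{P}=\mathsf{BPP}$~\cite{IW97}. More generally, a truth table of length $N$ and circuit complexity $S$ gives $\mathrm{poly}(N)$ strings that fool circuits of size $S^{\Omega(1)}$~\cite{SU05,Uma03}. For algebraic circuits, the known tradeoffs are weaker, and they depend on the field.

\subsection{The hitting set problem}

Let $\F$ be a field of characteristic $p\ge0$, and let $\size(P)$ be the size of a smallest algebraic circuit over $\F$ computing the formal polynomial $P$. Let $\cC(n,D,s)$ be the class of $n$-variate polynomials $C$ over $\F$ that have degree at most $D$ in each variable and satisfy $\size(C)\le s$. A \textbf{hitting set} for this class is a set of points, over $\F$ or an extension, on which no nonzero member vanishes identically. A \textbf{generator} for the class is a tuple $G$ of $n$ polynomials such that $C(G)\ne0$ for each nonzero member $C$. Its \textbf{seed length} is the number of variables of $G$.

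An efficiently computable hitting set is the same as a deterministic black-box algorithm for \emph{polynomial identity testing (PIT)}. We ask how small a hitting set one can compute from the coefficients of a hard polynomial.

\subsection*{Generators from designs}

Kabanets and Impagliazzo~\cite{KI04} carried the Nisan--Wigderson generator over to algebraic circuits. From a sufficiently hard multilinear polynomial in $m$ variables, they obtain seed length $O(m^2/\log n)$. This gives quasipolynomial hitting sets at best. By composing such generators repeatedly,~\cite{AGS19,KST23} showed that slightly nontrivial hitting sets for constant-variate circuits can be \emph{bootstrapped} to hitting sets of size $s^{\exp(\exp(O(\log^*s)))}$ for $\cC(s,s,s)$. Kumar, Saptharishi, and Tengse~\cite{KST23} asked whether one can reach polynomial size.

\subsection*{Generators from derivatives}

Guo, Kumar, Saptharishi, and Solomon~\cite{GKSS22} answered this question in characteristic zero. For an $m$-variate polynomial $P$ of degree $d$, their generator lists the first terms of the Taylor expansion of $P$ along a generic line. It has seed length $2m$, and it works for size $s$ and total degree $D$ provided
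\begin{equation}\label{eq:gkss}
\size(P)>s\cdot D\cdot d^3\cdot n^{10m}.
\end{equation}
They deduce that an explicit constant-variate family of hardness $d^{\Omega(1)}$ gives hitting sets of size $\mathrm{poly}(s)$ for $\cC(s,s,s)$.

The factor $n^{10m}$ confines this result to very hard polynomials. Consider a univariate polynomial of degree $N$ and hardness $S$, rewritten in $m$ variables with degree about $N^{1/m}$. Then~\eqref{eq:gkss} allows $n=S^{\Omega(1)}$ only if $S=N^{\Omega(1)}$, and it gives nothing if $S=2^{o(\sqrt{\log N})}$. The Boolean generators of~\cite{SU05,Uma03} have no such restriction. However, their analysis uses hardness as a function, and~\cite[Section 1.1]{GKSS22} leave open whether they can be adapted to algebraic circuits.

\subsection*{The role of the field characteristic}

Two things go wrong in small characteristic. First, the analysis in~\cite{GKSS22} recovers a polynomial from its derivatives by Euler's formula, which requires division by the degree. Second, the reconstruction finds a root of a circuit, and the known methods~\cite{Kal89} return only a $p^e$-th power of the root. No way is known to extract $p$-th roots of general circuits at polynomial cost.

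Andrews~\cite{And20} showed how to extract a $p$-th root at a multiplicative cost that is exponential in the number of variables. Together with bootstrapping, this turns constant-variate hardness $d^{\Omega(1)}$ into hitting sets of size $s^{\exp(\exp(O(\log^*s)))}$. To our knowledge, this has remained the best bound in small characteristic.

\subsection{Derivatives, divided differences, and folding}\label{sec:idea}

The first difficulty also occurs in coding theory. The list decoder of~\cite{BHKS24} for multivariate multiplicity codes uses Euler's formula in the same way as~\cite{GKSS22}. Venkitesh~\cite{Ven25} removed the resulting restriction on the characteristic by changing the code. In place of the derivative, he uses the \textbf{$\Q$-derivative}
\[
\DQ f(T)=\frac{f(\Q T)-f(T)}{(\Q-1)T},
\]
where $\Q$ has large multiplicative order. For $t\ne0$, an invertible triangular matrix relates
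\[
\big(f(t),\DQ f(t),\ldots,\DQ^{n-1}f(t)\big)\qquad\text{and}\qquad\big(f(t),f(\Q t),\ldots,f(\Q^{n-1}t)\big).
\]
The second vector is a symbol of a folded Reed--Solomon codeword~\cite{GR08}.

We make the same replacement in the generator of Theorem~\ref{thm:generator}. A circuit that vanishes on $\Q$-derivatives predicts one \emph{evaluation} of $f$ from others, and interpolation from evaluations works in every characteristic. The outputs in Theorem~\ref{thm:main} are also evaluations, at points chosen by a design. We use this choice to deal with the second difficulty.

\paragraph*{Conventions on the field.} A field is \emph{perfect} if $p=0$ or each of its elements is a $p$-th power. Finite fields and algebraically closed fields are perfect. For an imperfect field, our main theorem applies with hardness measured over the perfect closure. If $\F$ is a small finite field, our hitting sets lie in an extension of logarithmic degree, and otherwise they lie in $\F$. We count field operations, with $\Q$ given. Over finite fields and over $\mathbb{Q}$, the bit complexity is polynomial as well (Remark~\ref{rem:bits}).

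\subsection{Our results}\label{sec:results}

Throughout, $n,d\ge2$ and $m,D,s\ge1$ are integers, and logarithms are to base $2$. Our main result is the following tradeoff.

\begin{theorem}\label{thm:main}
There is an absolute constant $c\ge1$ for which the following holds. Let $\F$ be a perfect field and $\epsilon\in(0,1]$. Let $P\in\F[X_1,\ldots,X_m]$ have degree less than $d$ in each variable. Put $N=d^m$ and $\lambda=(nD)^{cm/\epsilon^2}$. If
\[
\size(P)>\lambda\cdot s\cdot(\log N)^c,
\]
then $\cC(n,D,s)$ has a hitting set of size at most $\lambda N^{1+\epsilon}$. It is computed deterministically from the coefficients of $P$ with at most $\lambda N^{1+\epsilon}$ field operations.
\end{theorem}

Call a family of polynomials \emph{explicit} if the full list of coefficients can be computed in time polynomial in its length.

\begin{corollary}\label{cor:main}
Let $\F$ be a perfect field. Fix constants $m\ge1$, $\delta>0$, and $\epsilon\in(0,1/4]$.
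\begin{enumerate}[{\normalfont(a)}]
\item \emph{Complete derandomization.} Suppose there is an explicit family of $m$-variate polynomials $P_d$, of individual degree less than $d$, with $\size(P_d)\ge d^\delta$ for all large $d$. Then a hitting set of size $\mathrm{poly}(s)$ for $\cC(s,s,s)$ can be computed with $\mathrm{poly}(s)$ operations.

\item \emph{Bootstrapping.} There is an integer $c'$, depending only on $m$ and $\delta$, such that the following holds for $s\ge2$ and $d=s^{c'}$. From any hitting set in $\F^m$ for $\cC(m,d-1,\lfloor d^\delta\rfloor)$ with at most $d^m-1$ points, one can compute a hitting set of size $\mathrm{poly}(s)$ for $\cC(s,s,s)$ with $\mathrm{poly}(s)$ operations.\footnote{The trivial hitting set has $d^m$ points. None of the constants depends on $\F$, so $\F$ may be a finite field that grows with $s$.}

\item \emph{All levels of hardness.} There is $\eta>0$, depending only on $\epsilon$, such that a univariate polynomial of degree less than $N$ and complexity $S>(\log N)^{2c}$ gives a hitting set of size at most $N^{1+\epsilon}$ for $\cC(s,s,s)$ whenever $2\le s\le S^\eta$.

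\item \emph{Nearly linear size.} Suppose there is an explicit family of univariate polynomials $P_N$, of degree less than $N$, with $\size(P_N)\ge N^{1-\epsilon}$ for all large $N$. Then $\cC(n,D,s)$ has an efficiently computable hitting set of size $O(s^{1+6\epsilon})\cdot(nD)^{O(1/\epsilon^2)}$.
\end{enumerate}
\end{corollary}

Items (a) and (b) are due to~\cite{GKSS22} in characteristic zero. In positive characteristic, they improve the bound of~\cite{And20} to a polynomial and answer the question of~\cite{KST23} for circuits. As far as we know, items (c) and (d) are new over every field. Item (c) is the algebraic counterpart of~\cite{SU05,Uma03}. In (d), the exponent of $s$ cannot be less than $1$.\footnote{Take $\min\{\lfloor s/3\rfloor,(D+1)^n\}$ monomials that form a set closed under taking divisors. Their span lies in $\cC(n,D,s)$, and a point over an extension of degree $\kappa$ imposes at most $\kappa$ linear conditions on it.} Boolean results of this strength assume hardness against nondeterministic circuits~\cite{DMOZ22} or one-way functions~\cite{CT21}, while (d) uses ordinary algebraic circuits. All of these statements are conditional, and we prove no new circuit lower bound.

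Since $\lambda$ is exponential in $m$, Theorem~\ref{thm:main} is meant for hard polynomials in few variables. Our second result handles any number of variables when the characteristic is zero or exceeds the individual degree of the \emph{tested} polynomial. The characteristic may be far smaller than the degree of the hard polynomial.

\begin{theorem}\label{thm:generator}
There is an absolute constant $c$ for which the following holds. Suppose $p=0$ or $p>D$. Let $P\in\F[X_1,\ldots,X_m]$ have degree less than $d$ in each variable. If
\[
\size(P)>s\cdot(nDmd)^c,
\]
then $\cC(n,D,s)$ has a generator of seed length $m+1$ and individual degree less than $\max\{m,nd\}$, and a hitting set of size at most $m(n^2Dd)^m$. Both are computed from $P$ with $(nDd)^{O(m)}$ field operations.
\end{theorem}

This replaces the factor $n^{10m}$ in~\eqref{eq:gkss} by a polynomial, and the seed length $O(m^2/\log n)$ of~\cite{KI04} by $m+1$. The generator uses no combinatorial design.

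We now outline the proofs. Both constructions remove the variables of $P$ one block at a time, while keeping a tuple of polynomials of a fixed small length.
\begin{enumerate}[(H1),leftmargin=*]
\item \emph{Pack.} Expand the current tuple in the next block of variables. Use the resulting polynomials as the coefficients of one polynomial $f(T)$.
\item \emph{Fold.} Output $n$ evaluations of $f$ on an orbit of $\Q$. Also pass a few evaluations of $f$ to the next level as the new tuple.
\end{enumerate}
Suppose a small circuit $C\ne0$ vanishes on the outputs of every level. Then at each level, $C$ lets us compute all coefficients of $f$ from a suitable small set of evaluations. We do not know which set is suitable, so the construction tries all candidates. At the last level, the tuple consists of constants. Working backwards, we get a circuit for $P$. Each level uses the circuit of the next level only once, so the costs \emph{add}. This proves Theorem~\ref{thm:generator}.

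In small characteristic, each prediction returns a $p^e$-th power, so we cannot afford a long chain of predictions. We therefore choose the positions in the orbit by a design, and make all predictions of a level in a single round. This leaves one Frobenius power per level. Extracting roots as in~\cite{And20} would multiply the circuit size at each level, so we avoid extracting them at all. We write the exponents of $P$ in base $B$, where $B$ is a power of $p$, and devote one level to each digit. Moving back one level then calls for the substitution $\psi(\X)\mapsto\psi(\X^B)$. Up to an automorphism of the constants, this is the map $\psi\mapsto\psi^B$. So the Frobenius power introduced by root finding performs a substitution that we needed anyway.

\paragraph*{Sources of the ingredients.} Prediction along an orbit comes from~\cite{TZS06,SU05}. Reading a codeword through a design is due to~\cite{NW94,Tre01}. Recursing on the advice of a reconstruction appears in~\cite{ISW06,TUZ07}. Folded evaluations are used to condense one layer at a time in the hitting sets of~\cite{FS13} for read-once oblivious branching programs. The hybrid argument followed by root finding is from~\cite{KI04,Kal89}, and carrying homogeneous components to keep costs additive is from~\cite{GKSS22}. Splitting exponents modulo $p$ and taking roots of constants appear in~\cite{And20}.

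\subsection*{Further questions}

Our reconstruction reuses gates, so it does not apply to formulas or branching programs. Can bootstrapping reach polynomial size in these models? Also, Theorem~\ref{thm:main} says nothing for multilinear $P$. We do not know whether exponential hardness of a multilinear polynomial gives hitting sets of polynomial size, over any field.

\section{Preliminaries}\label{sec:prelims}

We write $[n]=\{1,\ldots,n\}$ and $[0,n]=\{0,\ldots,n\}$. A \textbf{Frobenius exponent} is a number $q=p^e$ with $e\ge0$ if $p>0$, and is the number $q=1$ if $p=0$. In both cases, $x\mapsto x^q$ is additive. We often use the following standard fact. A nonzero polynomial in $t$ variables over an integral domain, with individual degree less than $|A|$, does not vanish on all of $A^t$.

\paragraph*{Circuits.} The leaves of a circuit are variables or arbitrary field constants. Its gates are additions and multiplications of fan-in two, and its size is the number of gates. A circuit may have several outputs. We say that polynomials $w_1,w_2,\ldots$ are \emph{computed from} $g_1,g_2,\ldots$ \emph{with $S$ gates} if some circuit of size at most $S$ outputs the former when its inputs are set to the latter. The circuits in our reconstructions only need to exist, so their constants may depend on all the data.

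\paragraph*{Field extensions.} Each construction specifies an integer $\theta\ge2$. We take $\K=\F$ if $|\F|>\theta$, and otherwise let $\K$ be the smallest extension with $|\K|>\theta$. Then $\kappa=[\K:\F]\le1+\log\theta$, and $\K$ is perfect if $\F$ is. At most $E(E-1)/2$ elements of $\K^\times$ have order less than $E$. So if $\theta\ge E^2$, there is $\Q\in\K^\times$ of order at least $E$, possibly infinite.

We build circuits over $\K$. For $P\in\F[\X]$, we have (see~\cite[Proposition 4.1]{Bur00})
\begin{equation}\label{eq:descent}
\size(P)\le O(\kappa^3)\cdot\size_\K(P).
\end{equation}
Indeed, fix an $\F$-basis of $\K$ containing $1$, and compute the $\kappa$ coordinates of each gate.

\begin{lemma}\label{lem:frobenius}
Let $\K$ be perfect of characteristic $p>0$, and let $B$ be a power of $p$. If a circuit over $\K$ with inputs $\X=(X_1,\ldots,X_m)$ outputs $\psi_1^B,\ldots,\psi_t^B$, then a circuit of the same size outputs $\psi_1(\X^B),\ldots,\psi_t(\X^B)$, where $\X^B=(X_1^B,\ldots,X_m^B)$.
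\end{lemma}
\begin{proof}
Taking the $B$-th root of each coefficient is a ring automorphism of $\K[\X]$ that fixes the variables. If $\psi=\sum_\gamma c_\gamma\X^\gamma$, it sends $\psi^B=\sum_\gamma c_\gamma^B\X^{B\gamma}$ to $\psi(\X^B)$. So it suffices to replace each constant in the circuit by its $B$-th root.
\end{proof}

\subsection{$\Q$-derivatives and folded evaluations}

Let $\Q\in\K\setminus\{0,1\}$, and let $\W$ be a possibly empty tuple of variables. The operator $\DQ$ of Section~\ref{sec:idea} acts $\K[\W]$-linearly on $\K[\W][T]$. It does not increase the degree in any variable.

\begin{lemma}[Change of basis, see~\cite{Ven25}]\label{lem:basis}
For each $t\in\K^\times$ and $i\ge1$, there is an invertible lower triangular matrix over $\K$ that maps $\big(f(\Q^jt)\big)_{0\le j<i}$ to $\big(\DQ^jf(t)\big)_{0\le j<i}$ for all $f\in\K[\W][T]$.
\end{lemma}
\begin{proof}
We have $\DQ^{j+1}f(t)=\big(\DQ^jf(\Q t)-\DQ^jf(t)\big)/((\Q-1)t)$. By induction on $j$, $\DQ^jf(t)$ is a fixed linear combination of $f(t),\ldots,f(\Q^jt)$ in which the last term has a nonzero coefficient.
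\end{proof}

\subsection{Homogeneous components and packing}

Fix a \emph{base point} $\alpha$, with one coordinate in $\K$ for each variable of $\W$. The \textbf{components} $g^{[h]}\in\K[\W]$ of $g\in\K[\W]$ at $\alpha$ are defined by
\[
g\big(\alpha+\tau(\W-\alpha)\big)=\sum_{h\ge0}g^{[h]}(\W)\,\tau^h.
\]
We call $h$ the \emph{order} of $g^{[h]}$. The map $g\mapsto g^{[h]}$ is $\K$-linear and does not increase the degree in any variable. It is unchanged if we regard $g$ as a polynomial in more variables and extend $\alpha$. We have $g^{[0]}=g(\alpha)$, $g^{[h]}=0$ for $h>\deg(g)$, and $g=\sum_hg^{[h]}$. Since substitution is a ring homomorphism,
\begin{equation}\label{eq:components}
(fg)^{[h]}=\sum_{j=0}^hf^{[j]}g^{[h-j]},\qquad\text{and}\qquad(g^q)^{[qh]}=\big(g^{[h]}\big)^q\quad\text{for each Frobenius exponent }q.
\end{equation}

Now let $\Z$ be a further block of variables. Let $\mu_0,\ldots,\mu_{b-1}$ list the monomials in $\Z$ of individual degree less than $B$. Consider a tuple $g=(g_0,\ldots,g_{M-1})$ with $g_j=\sum_{e<b}\mu_e\,g_{j,e}$ and $g_{j,e}\in\K[\W]$. Define
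\[
\Pack_\Z(g)=\sum_{j=0}^{M-1}\sum_{e=0}^{b-1}g_{j,e}\,T^{jb+e}\in\K[\W][T].
\]
Its degree in $T$ is less than $Mb$. By the \emph{coefficients} of an element of $\K[\W][T]$, we always mean its coefficients in $T$.

\begin{lemma}[Unpacking]\label{lem:unpack}
Fix a base point for $(\Z,\W)$, and let $\Delta\ge1$. The components of order at most $\Delta$ of the entries of $g$ are computed with $O(Mb^2\Delta^2)$ gates from $\Z$ and the components of order at most $\Delta$ of the coefficients of $\Pack_\Z(g)$.
\end{lemma}
\begin{proof}
Compute all $\mu_e$ with $b$ gates. Each $\mu_e^{[h]}$ is a linear combination of these, so all of them cost $O(b^2\Delta)$ gates. Then use $g_j^{[h]}=\sum_{e<b}\sum_{i\le h}\mu_e^{[i]}g_{j,e}^{[h-i]}$.
\end{proof}

\subsection{Predicting a polynomial from a vanishing circuit}

The next two lemmas are forms of the hybrid argument of~\cite{KI04} and the root finding of~\cite{Kal89}. We prove them, since we need to know exactly which inputs the resulting circuits use.

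\begin{lemma}\label{lem:predict}
Suppose $|\K|>D$, and let $R$ be a polynomial ring over $\K$. Let $C\in\cC(n,D,s)$ be nonzero, and let $g_1,\ldots,g_n\in R$ satisfy $C(g_1,\ldots,g_n)=0$. Then there exist $i\in[n]$, a Frobenius exponent $q\le D$, and $\Phi\in\K[Y_1,\ldots,Y_{i-1},U]$, of individual degree at most $D$ and circuit size $O(sD^2)$, such that
\[
\Phi(g_1,\ldots,g_{i-1},g_i^q)=0\qquad\text{and}\qquad\frac{\partial\Phi}{\partial U}(g_1,\ldots,g_{i-1},g_i^q)\ne0.
\]
In particular, $q=1$ if $p=0$ or $p>D$.
\end{lemma}
\begin{proof}
Let $i$ be least such that $C(g_1,\ldots,g_i,Y_{i+1},\ldots,Y_n)=0$, and write $g_{<i}=(g_1,\ldots,g_{i-1})$. By minimality, and since $|\K|>D$, there is $z\in\K^{n-i}$ with $\rho(Y)\coloneqq C(g_{<i},Y,z)\ne0$ in $R[Y]$. Write
\[
C(Y_1,\ldots,Y_{i-1},Y,z)=\sum_{t=0}^DC_t(Y_1,\ldots,Y_{i-1})\,Y^t,
\]
and put $C_t=0$ for $t>D$. By interpolation in $Y$, all the $C_t$ together have a circuit of size $O(sD^2)$.

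Since $\rho(g_i)=0$, we have $\rho=(Y-g_i)^{q\nu}\sigma(Y)$ with $\sigma\in R[Y]$ and $\sigma(g_i)\ne0$. Here $1\le q\nu\le D$, $q$ is a Frobenius exponent, and $\nu\ne0$ in $\K$. Split the exponents modulo $q$, as
\[
\rho(Y)=\sum_{j=0}^{q-1}Y^j\rho_j(Y^q),\qquad\sigma(Y)=\sum_{j=0}^{q-1}Y^j\sigma_j(Y^q).
\]
Since $(Y-g_i)^{q\nu}=(Y^q-g_i^q)^\nu$, we get $\rho_j(U)=(U-g_i^q)^\nu\sigma_j(U)$ for each $j$. Since $\sigma(g_i)\ne0$, we can fix $j$ with $\sigma_j(g_i^q)\ne0$. Define
\[
\Phi=\sum_{t\ge\nu-1}\binom{t}{\nu-1}C_{qt+j}\,U^{t-\nu+1}.
\]
This has the stated size and degree. Further, $\Phi(g_{<i},U)$ is the Hasse derivative of $\rho_j$ of order $\nu-1$. Hasse derivatives commute with translation, so expanding $\rho_j$ in powers of $U-g_i^q$ gives
\[
\Phi(g_{<i},U)\equiv\nu\,\sigma_j(g_i^q)\,(U-g_i^q)\pmod{(U-g_i^q)^2}.
\]
Both assertions follow.
\end{proof}

\begin{lemma}\label{lem:lift}
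Let $\Phi\in\K[Y_1,\ldots,Y_{i-1},U]$ have circuit size at most $s'$, where $s'\ge1$. Let $g=(g_1,\ldots,g_{i-1})$ and $w$ be polynomials in $\K[\W]$ with $\Phi(g,w)=0$. Suppose $\frac{\partial\Phi}{\partial U}(g,w)$ is nonzero at the base point $\alpha$. Then for each $H\ge1$, the components of $w$ of order at most $H$ are computed from those of $g_1,\ldots,g_{i-1}$ with $O(s'H^3)$ gates.
\end{lemma}
\begin{proof}
Let $\xi\in\K^\times$ be the value of $\frac{\partial\Phi}{\partial U}(g,w)$ at $\alpha$. Put $\widetilde g=\sum_jg^{[j]}\tau^j$, $\widetilde w=\sum_jw^{[j]}\tau^j$, and $\widetilde w_{<h}=\sum_{j<h}w^{[j]}\tau^j$. The component $w^{[0]}$ is a constant. For $h\ge1$, we have $2h\ge h+1$ and $\frac{\partial\Phi}{\partial U}(\widetilde g,\widetilde w_{<h})\equiv\xi\pmod\tau$. Hence
\[
0=\Phi(\widetilde g,\widetilde w)\equiv\Phi(\widetilde g,\widetilde w_{<h})+\xi\,w^{[h]}\tau^h\pmod{\tau^{h+1}}.
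\]
So $w^{[h]}$ is $-1/\xi$ times the coefficient of $\tau^h$ in $\Phi(\widetilde g,\widetilde w_{<h})$. Running the circuit for $\Phi$ on coefficient vectors modulo $\tau^{h+1}$ computes this with $O(s'h^2)$ new gates. Now sum over $h\le H$.
\end{proof}

\section{Hitting sets from hard polynomials}\label{sec:main}

We first prove Theorem~\ref{thm:generator}, where no Frobenius powers arise and the recursion is easiest to see. We then modify the construction to prove Theorem~\ref{thm:main}.

\subsection{A generator from $\Q$-derivatives}\label{sec:generator}

In this subsection, assume $p=0$ or $p>D$. Put
\[
L=nd,\qquad\Delta=md,\qquad\theta=mnDL^2.
\]
Choose $\K$ as in Section~\ref{sec:prelims}, and $\Q\in\K^\times$ of order at least $L$. ``Components'' will mean components of order at most $\Delta$.

Let $\mathsf{D}_{\Q,X_r}$ denote the $\Q$-derivative in $X_r$. Define tuples $G_r=(G_{r,0},\ldots,G_{r,n-1})$ by $G_0=(P,0,\ldots,0)$ and
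\[
F_r=\sum_{j=0}^{n-1}X_r^{jd}\,G_{r-1,j},\qquad G_r=\big(F_r,\ \mathsf{D}_{\Q,X_r}F_r,\ \ldots,\ \mathsf{D}_{\Q,X_r}^{n-1}F_r\big)\qquad\text{for }r\in[m].
\]
By induction, $F_r$ and the entries of $G_r$ have degree less than $L$ in each of $X_1,\ldots,X_r$, and degree less than $d$ in each other variable. Let $\Lambda_1,\ldots,\Lambda_m$ be the Lagrange basis for $m$ distinct elements of $\K$. Our generator is
\[
G(X_0,X_1,\ldots,X_m)=\sum_{r=1}^m\Lambda_r(X_0)\,G_r(X_1,\ldots,X_m).
\]
One level of the reconstruction recovers a polynomial from its $\Q$-derivatives at a single point.

\begin{proposition}\label{pro:block}
Let $f\in\K[\W][T]$ have degree less than $L$ in $T$. Suppose its coefficients have individual degree less than $d$ and total degree at most $\Delta$. Suppose a nonzero $C\in\cC(n,D,s)$ satisfies
\[
C\big(f,\DQ f,\ldots,\DQ^{n-1}f\big)=0.
\]
Then there exist $t\in\K^\times$ and a nonzero $J\in\K[\W]$, of individual degree less than $DL^2$, with the following property. At each base point $\alpha$ with $J(\alpha)\ne0$, the components of all coefficients of $f$ are computed from the components of $f(t),\DQ f(t),\ldots,\DQ^{n-1}f(t)$ with $O(sD^2L^3\Delta^3)$ gates.
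\end{proposition}
\begin{proof}
Apply Lemma~\ref{lem:predict} in $R=\K[\W][T]$. Since $q=1$, we get $i$ and $\Phi$ with
\[
\Phi\big(f,\ldots,\DQ^{i-1}f\big)=0,\qquad J_0(T)\coloneqq\frac{\partial\Phi}{\partial U}\big(f,\ldots,\DQ^{i-1}f\big)\ne0.
\]
The degree of $J_0$ is at most $nD(L-1)$ in $T$, and at most $nD(d-1)<DL$ in each variable of $\W$. So at most $nD(L-1)L<|\K^\times|$ elements $t$ satisfy $J_0(\Q^ht)=0$ in $\K[\W]$ for some $h\in[0,L-1]$. Choose any other $t\in\K^\times$, and put $J=\prod_{h=0}^{L-1}J_0(\Q^ht)$.

Suppose $J(\alpha)\ne0$. Call a polynomial \emph{known} once its components have been computed. By Lemma~\ref{lem:basis}, linear combinations of the inputs make $f(\Q^jt)$ known for $0\le j\le i-2$. Now proceed through $h=0,\ldots,L-i$, and write $t'=\Q^ht$. At the start of step $h$, the values $f(\Q^jt')$ with $0\le j\le i-2$ are known. We compute, in turn, the components of
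\begin{itemize}
\item $\DQ^jf(t')$ for $0\le j\le i-2$, by Lemma~\ref{lem:basis};
\item $\DQ^{i-1}f(t')$, by Lemma~\ref{lem:lift}, which applies because $J_0(t')$ is nonzero at $\alpha$;
\item $f(\Q^{i-1}t')$, by Lemma~\ref{lem:basis}.
\end{itemize}
Each step uses $O(n^2\Delta+sD^2\Delta^3)$ gates. At the end, $f$ is known at the $L$ distinct points $t,\Q t,\ldots,\Q^{L-1}t$. Interpolation gives the components of its coefficients with $O(L^2\Delta)$ more gates.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:generator}]
Let $C\in\cC(n,D,s)$ be nonzero. We claim that $C(G_r)\ne0$ for some $r\in[m]$. Suppose not.

We choose $t_1,\ldots,t_m\in\K^\times$ in this order. Given $t_1,\ldots,t_{r-1}$, put
\[
f_r(T)=F_r(t_1,\ldots,t_{r-1},T,X_{r+1},\ldots,X_m).
\]
The operator $\mathsf{D}_{\Q,X_r}$ commutes with substituting constants for the other variables. So $C(G_r)=0$ implies $C(f_r,\ldots,\DQ^{n-1}f_r)=0$. Let $t_r$ and $J_r$ be given by Proposition~\ref{pro:block} for $f_r$. Put $g_r=G_r(t_1,\ldots,t_r,X_{r+1},\ldots,X_m)$ for $r\in[0,m]$. With $\mu_e=X_r^e$ for $e<d$, we have
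\[
g_r=\big(\DQ^jf_r(t_r)\big)_{0\le j<n}\qquad\text{and}\qquad f_r=\Pack_{X_r}(g_{r-1})\qquad\text{for }r\in[m].
\]
The product $J_1\cdots J_m$ is nonzero and has individual degree less than $mDL^2<|\K|$. Fix a base point $\alpha\in\K^m$ at which it does not vanish.

The entries of $g_m$ are constants. From the components of $g_r$, Proposition~\ref{pro:block} gives those of the coefficients of $f_r$, and Lemma~\ref{lem:unpack} then gives those of $g_{r-1}$. After $m$ such steps, we have the components of $P$, and we add them. Thus $\size_\K(P)=O(msD^2L^3\Delta^3)$. By~\eqref{eq:descent}, this contradicts the hypothesis if $c$ is large enough. The claim follows.

Each $G_r$ is a specialization of $G$, so $C(G)\ne0$. Also, each $C(G_r)$ has individual degree less than $nDL=n^2Dd$. So $\bigcup_{r\in[m]}G_r(A^m)$ is a hitting set for any $A\subseteq\K$ with $|A|=n^2Dd$. All polynomials in the definition of $G_r$ have at most $L^m$ coefficients, which gives the bound on the number of operations.
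\end{proof}

\subsection{Hitting sets in every characteristic}\label{sec:all}

Now let $\F$ be any perfect field, and put $a=\lceil8/\epsilon\rceil$. We choose a base $B$ and a Frobenius exponent $q_*$ as follows.
\begin{itemize}
\item If $0<p\le D$, let $B$ be the least power of $p$ with $B\ge(nD)^{3a}$, and let $q_*=B$.
\item Otherwise, let $B=(nD)^{3a}$ and $q_*=1$.
\end{itemize}
In both cases, every Frobenius exponent $q\le D$ divides $q_*$. Put
\begin{gather*}
b=B^m,\qquad\beta=b^{1+6/a},\qquad\ell=\lceil\log_Bd\rceil,\qquad\Delta=m\ell B,\\
k=\left\lceil\frac{a}{a-2}\log(n^2b)\right\rceil,\qquad E=2^{(a-1)k},\qquad M=\left\lfloor\frac{E}{nb}\right\rfloor,\qquad L=Mb.
\end{gather*}
There will be $\ell$ levels. Each level packs $M$ polynomials into one with $L$ coefficients, and evaluates it at $E$ points. We have $(nD)^{3am}\le b\le(nD)^{(3a+1)m}$, and so $b^{O(a)}=(nD)^{O(m/\epsilon^2)}$. Also, $a/(a-2)\le1+4/a\le2$ and $n^3\le b^{1/a}$. Therefore
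\begin{equation}\label{eq:parameters}
n2^k\le2n^5b^{1+4/a}\le\beta,\qquad(nDB)^m\le\beta,\qquad nb^2\le E\le2^{ak}\le b^{a+6}.
\end{equation}
In particular, $M\ge1$. Take $\theta=\ell E^2$, choose $\K$ as in Section~\ref{sec:prelims}, and let $\Q\in\K^\times$ have order at least $E$. We will use only that $\Q^0,\ldots,\Q^{E-1}$ are distinct. Again, ``components'' means components of order at most $\Delta$, unless stated otherwise.

We first choose positions in the orbit of $\Q$. This is the Nisan--Wigderson construction~\cite{NW94,Tre01}, applied to the complements of a design so that few seed bits have to be fixed.

\begin{proposition}\label{pro:design}
In time $b^{O(a)}$, one can construct maps $u_1,\ldots,u_n:\{0,1\}^{ak}\to[0,E-1]$ and a family $\cV$ of at most $\beta$ subsets of $[0,E-1]$, each of size $M$, with the following property. For every map $\chi:\{0,1\}^{ak}\to[n]$, there exist $i\in[n]$, $V\in\cV$, and $\Sigma\subseteq\{0,1\}^{ak}$ with $|\Sigma|=L$, such that
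\begin{enumerate}[{\normalfont(a)}]
\item $\chi(y)=i$ and $u_1(y),\ldots,u_{i-1}(y)\in V$ for all $y\in\Sigma$;
\item $u_i$ is injective on $\Sigma$.
\end{enumerate}
\end{proposition}
\begin{proof}
We have $k\ge\log b\ge3a\log n$. By the Chernoff bound, a uniformly random word in $[a]^k$ agrees with a fixed word in more than $2k/a$ positions with probability at most $\exp(-k/(3a))\le1/n$. So a greedy search finds $n$ words, any two of which agree in at most $2k/a$ positions. Let $\Gamma_1,\ldots,\Gamma_n\subseteq[k]\times[a]$ be their graphs. Then $|\Gamma_i|=k$, and
\[
|\Gamma_i\setminus\Gamma_j|\ge(1-2/a)k\ge\log(n^2b)\qquad\text{for }j\ne i.
\]
Index the bits of a seed $y\in\{0,1\}^{ak}$ by $[k]\times[a]$. Let $u_j(y)$ be the integer whose binary digits are the $(a-1)k$ bits of $y$ outside $\Gamma_j$, in a fixed order.

Fix $i\in[n]$ and an assignment $\omega$ to the bits in $\Gamma_i$. For $j<i$, this fixes at least $\log(n^2b)$ digits of $u_j(y)$. Hence the set
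\[
\{u_j(y):j<i,\ y\text{ extends }\omega\}
\]
has at most $n\cdot E/(n^2b)$ elements, and thus at most $M$. Enlarge it to a set $V_{i,\omega}\subseteq[0,E-1]$ of size $M$. Let $\cV$ consist of all these sets. Then $|\cV|\le n2^k\le\beta$. The construction takes time polynomial in $2^{ak}\le b^{a+6}$.

Given $\chi$, some $i$ is taken on at least $2^{ak}/n$ seeds. At least $2^{ak}/(n2^k)=E/n\ge L$ of these seeds have the same restriction $\omega$ to $\Gamma_i$. Let $\Sigma$ consist of $L$ of them, and take $V=V_{i,\omega}$. Then (a) holds by construction. Item (b) holds because $\omega$ and $u_i(y)$ together determine $y$.
\end{proof}

For $f\in\K[\W][T]$, a seed $y$, and $V\in\cV$ listed in increasing order, define
\[
\Fold_y(f)=\big(f(\Q^{u_1(y)}),\ldots,f(\Q^{u_n(y)})\big),\qquad\Fold_V(f)=\big(f(\Q^v)\big)_{v\in V}.
\]
The next statement replaces Proposition~\ref{pro:block}. No predicted value is used to predict another one.

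\begin{proposition}\label{pro:round}
Let $f\in\K[\W][T]$ have degree less than $L$ in $T$. Suppose its coefficients have individual degree less than $B$ and total degree at most $\Delta$. Suppose a nonzero $C\in\cC(n,D,s)$ satisfies
\[
C(\Fold_y(f))=0\qquad\text{for all }y\in\{0,1\}^{ak}.
\]
Then there exist $V\in\cV$ and a nonzero $J\in\K[\W]$, of individual degree less than $E^2$, with the following property. At each base point $\alpha$ with $J(\alpha)\ne0$, the polynomials $(\varphi^{[h]})^{q_*}$, for all coefficients $\varphi$ of $f$ and all $h\le\Delta$, are computed from the components of $\Fold_V(f)$ with $s\,b^{O(a)}\Delta^3$ gates.
\end{proposition}
\begin{proof}
For each seed $y$, apply Lemma~\ref{lem:predict} to $\Fold_y(f)$. This gives an index $\chi(y)$, a Frobenius exponent $q_y\le D$, and a polynomial $\Phi_y$. Let $i,V,\Sigma$ be given by Proposition~\ref{pro:design} for this map $\chi$. For $y\in\Sigma$, put $w_y=f(\Q^{u_i(y)})$, and let $g_y$ consist of the first $i-1$ entries of $\Fold_y(f)$. Then
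\[
\Phi_y(g_y,w_y^{q_y})=0,\qquad J_y\coloneqq\frac{\partial\Phi_y}{\partial U}(g_y,w_y^{q_y})\ne0.
\]
The substituted polynomials have individual degree less than $DB$, so $J_y$ has individual degree less than $nD^2B$. Hence $J=\prod_{y\in\Sigma}J_y$ has individual degree less than $LnD^2B\le ED^2B\le Eb^2\le E^2$.

Suppose $J(\alpha)\ne0$, and let $y\in\Sigma$. By Proposition~\ref{pro:design}(a), every entry of $g_y$ is an entry of $\Fold_V(f)$. So its components of order at most $\Delta$ are inputs, and those of higher order are zero. Apply Lemma~\ref{lem:lift} with $w=w_y^{q_y}$ and $H=q_y\Delta$. By~\eqref{eq:components}, with $O(sD^5\Delta^3)$ gates we obtain
\[
\big(w_y^{q_y}\big)^{[q_yh]}=\big(w_y^{[h]}\big)^{q_y}\qquad\text{for all }h\le\Delta.
\]
Since $q_y$ divides $q_*$, another $O(\Delta\log B)$ gates give $(w_y^{[h]})^{q_*}$ for all $h\le\Delta$.

By Proposition~\ref{pro:design}(b), the $w_y$ are the values of $f$ at $L$ distinct points of $\K$. So each coefficient of $f$ has the form $\varphi=\sum_{y\in\Sigma}c_yw_y$ with $c_y\in\K$. Since $q_*$ is a Frobenius exponent,
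\[
\big(\varphi^{[h]}\big)^{q_*}=\sum_{y\in\Sigma}c_y^{q_*}\big(w_y^{[h]}\big)^{q_*}.
\]
These sums take $O(L^2\Delta)$ gates in all. The total is $s\,b^{O(a)}\Delta^3$ by~\eqref{eq:parameters}.
\end{proof}

\paragraph*{The hitting set.} Introduce blocks of variables $\Z_r=(Z_{r,1},\ldots,Z_{r,m})$ for $r\in[\ell]$. For $r\in[0,\ell]$, let $R_r=\K[\Z_{r+1},\ldots,\Z_\ell]$, so that $R_\ell=\K$. Writing the exponents of $P$ in base $B$ gives a polynomial $\widehat P\in R_0$, of individual degree less than $B$, such that
\[
P(\X)=\widehat P\big(\X,\X^B,\ldots,\X^{B^{\ell-1}}\big).
\]
Define families $\cF_r\subseteq R_r[T]$ for $r\in[\ell]$ by
\begin{align*}
\cF_1&=\big\{\Pack_{\Z_1}(\widehat P,0,\ldots,0)\big\},\\
\cF_{r+1}&=\big\{\Pack_{\Z_{r+1}}(\Fold_V(f)):f\in\cF_r,\ V\in\cV\big\},
\end{align*}
where the tuple in the first line has length $M$. Each $f\in\cF_r$ has degree less than $L$ in $T$. Its coefficients have individual degree less than $B$, and hence total degree at most $\Delta$. Let $A=\{\Q^j:0\le j<nDB\}$, which has $nDB$ elements since $nDB\le E$. Our hitting set is
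\[
\cH=\Big\{\Fold_y(f)(z):r\in[\ell],\ f\in\cF_r,\ y\in\{0,1\}^{ak},\ z\in A^{m(\ell-r)}\Big\}\subseteq\K^n.
\]

\begin{proposition}\label{pro:size}
The set $\cH$ has at most $b^{O(a)}N^{1+\epsilon}$ points, and it is computed with $b^{O(a)}N^{1+\epsilon}$ field operations.
\end{proposition}
\begin{proof}
Since $B^{\ell-1}<d$, we have $b^{\ell-1}<N$. So $\beta^{\ell-1}\le N^{1+6/a}$, and $\ell\le2^{\ell-1}\le b^{(\ell-1)/a}\le N^{1/a}$. We have $|\cF_r|\le\beta^{r-1}$, and $|A|^m\le\beta$ by~\eqref{eq:parameters}. Thus
\[
|\cH|\le\sum_{r=1}^\ell\beta^{r-1}\cdot2^{ak}\cdot\beta^{\ell-r}\le\ell\,b^{a+6}\beta^{\ell-1}\le b^{a+6}N^{1+7/a}.
\]
Each $f\in\cF_r$ is stored as $Lb^{\ell-r}$ field elements. Computing $f(\Q^v)$ for all $v<E$ takes $O(ELb^{\ell-r})$ operations. The members of $\cF_{r+1}$ that come from $f$ are rearrangements of these data. Evaluating the $E$ polynomials $f(\Q^v)$ on the grid $A^{m(\ell-r)}$, one variable at a time, takes $O(Em\ell B\beta^{\ell-r})$ operations. Summing over $f$ and $r$ gives $\ell^2b^{O(a)}\beta^{\ell-1}\le b^{O(a)}N^{1+8/a}$ operations. Finally, $8/a\le\epsilon$.
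\end{proof}

It remains to show that a circuit which $\cH$ fails to hit yields a small circuit for $P$.

\begin{proposition}\label{pro:reconstruct}
If a nonzero $C\in\cC(n,D,s)$ vanishes on $\cH$, then $\size_\K(P)\le s\,b^{O(a)}\ell^4$.
\end{proposition}
\begin{proof}
For $f\in\cF_r$ and any seed $y$, the polynomial $C(\Fold_y(f))\in R_r$ has individual degree at most $nD(B-1)<|A|$. It vanishes on $A^{m(\ell-r)}$, so it is zero. Hence Proposition~\ref{pro:round} applies to every member of every $\cF_r$.

We now select one member at each level. Put $g_0=(\widehat P,0,\ldots,0)$. For $r=1,\ldots,\ell$, put $f_r=\Pack_{\Z_r}(g_{r-1})\in\cF_r$, let $V_r$ and $J_r$ be given by Proposition~\ref{pro:round} for $f_r$, and put $g_r=\Fold_{V_r}(f_r)$. The product $J_1\cdots J_\ell$ is nonzero and has individual degree less than $\ell E^2<|\K|$. Fix a base point $\alpha\in\K^{m\ell}$ at which it does not vanish. All components below are taken at $\alpha$.

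For $r\in[0,\ell]$, let $\pi_r:R_r\to\K[\X]$ be the $\K$-algebra homomorphism given by
\[
\Z_{r+1}\mapsto\X,\qquad\Z_{r+2}\mapsto\X^B,\qquad\ldots,\qquad\Z_\ell\mapsto\X^{B^{\ell-r-1}}.
\]
Then $\pi_0(\widehat P)=P$, and for $r\ge1$,
\begin{equation}\label{eq:shift}
\pi_{r-1}(\Z_r)=\X,\qquad\pi_{r-1}(\psi)=(\pi_r\psi)(\X^B)\quad\text{for all }\psi\in R_r.
\end{equation}
By downward induction on $r$, we construct a circuit $\Psi_r$ with inputs $\X$ that outputs $\pi_r(g^{[h]})$ for all entries $g$ of $g_r$ and all $h\le\Delta$. For $r=\ell$, these are constants, so no gates are needed. We obtain $\Psi_{r-1}$ from $\Psi_r$ in three steps.
\begin{enumerate}[(i)]
\item \emph{Decode.} Feed the outputs of $\Psi_r$ into the circuit of Proposition~\ref{pro:round} for $f_r$. Evaluating a circuit over $\K$ commutes with the homomorphism $\pi_r$. So the combined circuit outputs $\big(\pi_r(\varphi^{[h]})\big)^{q_*}$ for all coefficients $\varphi$ of $f_r$ and all $h\le\Delta$.

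\item \emph{Shift by one digit.} If $q_*=B$, apply Lemma~\ref{lem:frobenius} to the whole combined circuit. This adds no gates. If $q_*=1$, replace its inputs $\X$ by $\X^B$, which adds $O(m\log B)$ gates. In both cases, the outputs become $\big(\pi_r(\varphi^{[h]})\big)(\X^B)$. By~\eqref{eq:shift}, these are the polynomials $\pi_{r-1}(\varphi^{[h]})$.

\item \emph{Unpack.} Feed these outputs and $\X=\pi_{r-1}(\Z_r)$ into the circuit of Lemma~\ref{lem:unpack} for $f_r=\Pack_{\Z_r}(g_{r-1})$. This adds $O(Mb^2\Delta^2)$ gates. The result outputs $\pi_{r-1}(g^{[h]})$ for all entries $g$ of $g_{r-1}$ and all $h\le\Delta$.
\end{enumerate}
So $\Psi_{r-1}$ has at most $s\,b^{O(a)}\Delta^3$ more gates than $\Psi_r$. Finally, $P=\sum_{h\le\Delta}\pi_0(\widehat P^{[h]})$ is a sum of outputs of $\Psi_0$. There are $\ell$ levels and $\Delta\le\ell b^2$, so the bound follows.
\end{proof}

We can now deduce the results stated in the introduction.

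\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose $\cH$ is not a hitting set. We have $\kappa\le1+\log(\ell E^2)\le\ell\,b^{O(a)}$ and $\ell\le2\log N$. So Proposition~\ref{pro:reconstruct} and~\eqref{eq:descent} give
\[
\size(P)\le s\,b^{O(a)}\ell^7\le s\cdot(nD)^{O(m/\epsilon^2)}\cdot(\log N)^7.
\]
All implied constants are absolute, so this contradicts the hypothesis if $c$ is large enough. For such $c$, Proposition~\ref{pro:size} also gives the stated size and number of operations.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
\begin{enumerate}[(a)]
\item Assume $s\ge2$. Use Theorem~\ref{thm:main} with $n=D=s$ and with $1$ in place of $\epsilon$, so that $\lambda=s^{2cm}$. Take $d=s^{c'}$ for a large integer constant $c'$. Then $d^\delta>s^{2cm+1}(m\log d)^c$, so the theorem applies to $P_d$. The resulting bound is $\lambda d^{2m}=\mathrm{poly}(s)$.

\item The polynomials of individual degree less than $d$ form a space of dimension $d^m$. As in~\cite{HS80,Agr05}, solve a linear system to find a nonzero such polynomial $P$ that vanishes on the given set. Since that set is a hitting set, $\size(P)>d^\delta$. Now argue as in (a).

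\item Take $\eta=\epsilon^3/(32c)$. Use Theorem~\ref{thm:main} with $m=1$, $n=D=s$, and $\epsilon/2$ in place of $\epsilon$. Then $\lambda=s^{8c/\epsilon^2}\le S^{\epsilon/4}$ and $s\le S^{1/4}$, so $\lambda s(\log N)^c<S$. Horner's rule gives $S\le2N\le N^2$. Hence $\lambda N^{1+\epsilon/2}\le N^{1+\epsilon}$.

\item Use Theorem~\ref{thm:main} with $m=1$. For large $N$, we have $(\log N)^c<N^\epsilon$. So the theorem applies to $P_N$ for some $N=O\big((\lambda s)^{1/(1-2\epsilon)}\big)$. The bound follows from $(1+\epsilon)/(1-2\epsilon)\le1+6\epsilon$.\qedhere
\end{enumerate}
\end{proof}

\begin{remark}\label{rem:bits}
If $\F$ is finite, exhaustive search finds $\K$ and $\Q$ in time $\mathrm{poly}(\theta,\log|\F|)$. For $\Q$, it suffices to try $E^2$ nonzero elements. If $\F=\mathbb{Q}$, take $\Q=2$. Then every value derived from $P$ while computing $\cH$ is a linear combination of the coefficients of $P$, with integer weights of bit length $\ell\,b^{O(a)}$. In both cases, $\cH$ is computed in time polynomial in $\lambda$, $N$, and the bit length of the coefficients. So over each finite field, the hypothesis of Corollary~\ref{cor:main}(a) gives a deterministic polynomial-time black-box identity test for circuits of polynomial degree.
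\end{remark}

\newpage
\end{document}
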